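# De Giorgi's theorem for anisotropic operators: singular kernels and the local limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sums of one-dimensional operators of $p_i$-Laplace type, one for each coordinate direction, with bounded measurable coefficients. In the nonlocal case, where the kernel is singular with respect to Lebesgue measure, we prove that bounded weak solutions are Hölder continuous for all orders and all exponents. In the local case we prove that this holds if and only if $1/p+\sum_{p_i>p}1/p_i\le 1$, where $p=\min p_i$. In particular, De Giorgi's theorem fails for the anisotropic $p$-Laplace equation, already in the plane.

## 1. Introduction

Regularity theory rests on estimates that survive the introduction of bounded measurable coefficients. De Giorgi [DeG57] proved that a bounded weak solution of a uniformly elliptic equation $\partial_i(a_{ij}\partial_ju)=0$ in $Q_1=(-1,1)^d$ satisfies
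$$|u(x)-u(y)|\le C|x-y|^\gamma\qquad (x,y\in Q_{1/2}). \tag{1.1}$$
Here $\gamma>0$ depends only on $d$ and the ellipticity, and $C$ depends in addition on $\|u\|_\infty$. Aronson's bounds [Aro68] are the counterpart for the fundamental solution. Estimate (1.1) extends to equations with $p$-growth [LaUr68]. The same principle holds for nonlocal operators with isotropic kernels, both linear [ChKu03, Kas09] and nonlinear [DKP16, Coz17].

Kassmann, Kim and Kumagai [KKK22], completing work of Xu [Xu13], showed that heat kernel bounds are robust also for a singular kernel. Their model operator is $\sum_i(-\partial_{ii})^{\alpha/2}$, whose process jumps only parallel to the axes. The corresponding Hölder estimates are in [KaSc14, DyKa20]. Since the model is a sum of one-dimensional operators, each direction can be given its own operator. The orders may differ [ChKa20, KaKa21], and the operators may be nonlinear with a common growth exponent [ChKi22]. The aim of this work is to decide whether robustness persists when the growth exponent also depends on the direction.

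We now define the operators. Let $d\ge2$, $\Lambda\ge1$, $p_1,\dots,p_d\in(1,\infty)$ and $J_i(t)=|t|^{p_i-2}t$. Coefficients are always measurable functions $a_i$ with $\Lambda^{-1}\le a_i\le\Lambda$.

In the *nonlocal case* we are given $s_1,\dots,s_d\in(0,1)$ and set $\alpha_i=s_ip_i$. With $x'=x+he_i$ and $d\mu_i=|h|^{-1-\alpha_i}\,dh\,dx$, let
$$\mathcal E(u,\varphi)=\sum_{i=1}^d\iint J_i\big(u(x')-u(x)\big)\big(\varphi(x')-\varphi(x)\big)\,a_i(x,x')\,d\mu_i ,$$
where $a_i(x,x')=a_i(x',x)$. For $p_i=2$ and $\alpha_i=\alpha$ this is the Dirichlet form of [KKK22]. The energy of $u$ in $\Omega$ is $\sum_i\iint_{x\in\Omega}|u(x')-u(x)|^{p_i}d\mu_i$, and "bounded" means bounded on $\mathbb R^d$.

In the *local case* we set $s_i=1$, $\alpha_i=p_i$ and
$$\mathcal E(u,\varphi)=\sum_{i=1}^d\int a_i(x)J_i(\partial_iu)\,\partial_i\varphi\,dx .$$
The energy of $u$ in $\Omega$ is $\sum_i\int_\Omega|\partial_iu|^{p_i}$. The associated equation is the anisotropic $p$-Laplace equation
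$$\sum_{i=1}^d\partial_i\big(a_i(x)|\partial_iu|^{p_i-2}\partial_iu\big)=0. \tag{1.2}$$

In both cases, a test function in $\Omega$ is a bounded function of finite energy with compact support in $\Omega$. A bounded function $u$ of locally finite energy in $\Omega$ is a *weak solution* if $\mathcal E(u,\varphi)=0$ for all test functions $\varphi$.

Our first result imposes no condition on the exponents.

**Theorem 1.1.** *In the nonlocal case, every bounded weak solution in $Q_1$ has a representative satisfying (1.1). The exponent $\gamma>0$ depends only on $d,\Lambda,(p_i),(s_i)$, and $C$ depends in addition on $\|u\|_\infty$.*

In the local case the answer is decided by the number
$$\Theta=\frac1p+\sum_{i:\,p_i>p}\frac1{p_i},\qquad p=\min_ip_i .$$
The smallest exponent is counted once, whatever its multiplicity.

**Theorem 1.2.** *Consider the local case.*

*(i) If $\Theta\le1$, the conclusion of Theorem 1.1 holds for equation (1.2).*

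*(ii) If $\Theta>1$, there are $\Lambda\ge1$, coefficients $a_i$, and a bounded weak solution $u$ of (1.2) in $\mathbb R^d$ whose essential oscillation exceeds $1$ in every neighbourhood of the origin.*

Part (i) covers equal exponents and $(2,\dots,2,q)$ for every $q>2$. Part (ii) covers $(\frac32,2)$ in the plane and $(2,q,q)$ in $\mathbb R^3$ for every $2<q<4$. By convexity, the solution in (ii) is a local minimizer of $\sum_i\int a_i|\partial_iu|^{p_i}/p_i$.

The Hölder estimates of [DyKa20, ChKa20, ChKi22] remain valid as the operators become local. With different growth exponents this can fail.

**Corollary 1.3.** *Let $\Theta>1$. There is $\Lambda$ such that for each $s\in(\frac12,1)$ some nonlocal equation with $s_1=\dots=s_d=s$ has a weak solution $u_s$ in $Q_1$, with $|u_s|\le2$ and $\liminf_{s\to1}\operatorname{osc}_{Q_r}u_s>1$ for every $r>0$.*

The regularity problem for (1.2) goes back to Giaquinta [Gia87] and Marcellini [Mar87], who showed that solutions can be unbounded when the exponents are far apart. Boundedness must therefore be assumed, or enforced by a condition as in [FuSb93]. Whether *bounded* solutions are continuous has been a well-known open question, see [DGV16, LSV20, CMV23], and we are not aware of an earlier answer.

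For constant coefficients and $p_i\ge2$, bounded solutions are Lipschitz [BoBr20]. For measurable coefficients, Hölder continuity is known when $\max p_i-\min p_i$ is small in terms of the data [DGV16]. There are also results for special exponents and special forms of the equation [LiSk09, LSV20]. Theorem 1.2 shows that the smallness in [DGV16] must depend on $\Lambda$. It also shows that for $\Theta>1$ no continuity result can rest on growth and ellipticity alone. Bounded discontinuous minimizers are known for integrands whose growth changes from point to point [FMM04]; in (1.2) the growth is the same everywhere. Nonlocal operators with different $p_i$ were considered in [CKW23] in connection with existence questions.

We describe what is new in the proofs. The boxes on which the equation is balanced change their shape with the level of $u$. De Giorgi's method provides positivity on most of a fixed box, but the remaining set may contain the thin box that is needed at a lower level.

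- In the nonlocal case we first find positivity on *some* small box. We then move this box to the desired place by $d$ jumps parallel to the axes. The same chains of jumps underlie the product form of the bounds in [KKK22].
- For $\Theta\le1$ we take the infimum of $u$ over the directions with $p_i>p$. The condition $\Theta\le1$ prevents this infimum from jumping, which replaces De Giorgi's isoperimetric inequality.
- For $\Theta>1$ we construct a homogeneous function that attains its maximum and its minimum on two opposite half-lines. Its flux has the wrong sign in some coordinates, and we correct the signs by a fine lamination.

For $(p_1,p_2)=(\frac32,2)$ and $x_1>0$, the last mechanism is visible in the pair
$$\bar u=x_2^4/x_1^3,\qquad \bar\sigma=(-3x_2^2/x_1^2,\,-2x_2^3/x_1^3).$$
Here $\operatorname{div}\bar\sigma=0$ and $\bar\sigma\cdot\nabla\bar u=(9-8)(x_2/x_1)^6$.

Several tools are classical. Intrinsic scaling is due to DiBenedetto [DiB93], and the additional positive term in the nonlocal Caccioppoli inequality was exploited in [CCV11, Coz17]. Lemma 3.1 adapts the fact that integer-valued VMO functions are constant [BrNi95]. Laminates were used to produce anisotropy in [MaSp69] and irregular solutions in [MüŠv03]. The pyramids in Section 4 come from [Cel93].

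One natural question is not answered here.

**Problem.** *Suppose that some directions are local and the others nonlocal. Does (1.1) hold whenever the local directions alone satisfy $\Theta\le1$?*

Section 2 reduces the theorems to three lemmas and two propositions. The lemmas are proved in Section 3. The propositions and Corollary 1.3 are proved in Section 4. Two elementary facts are deferred to an appendix.

## 2. Auxiliary results and strategy of the main proofs

*Notation.* We write $Q_r(x)=x+(-r,r)^d$, $Q_r=Q_r(0)$, $p=\min p_i$ and $P=\max p_i$. Inequalities between functions hold almost everywhere, and infima and oscillations are essential ones. Unless stated otherwise, constants depend only on $d,\Lambda,(p_i),(s_i)$. We write $f\asymp g$ if $f/g$ lies between two positive constants.

### 2.1. Strategy of the main proofs

For $\tau\ge0$, let $\mathcal S(\Omega,\tau)$ be the class of bounded functions $u\ge0$ of locally finite energy in $\Omega$ such that, for some choice of coefficients,
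$$\mathcal E(u,\varphi)\ge-\tau\int\varphi\quad\text{for all test functions }\varphi\ge0\text{ in }\Omega .$$
In the nonlocal case we require $u\ge0$ on all of $\mathbb R^d$. Consider the following condition.

**(O)** There are $\kappa,r\in(0,\frac12)$ and $\tau\ge0$, with $\tau>0$ in the nonlocal case, such that the following holds. If $u_1,u_2\in\mathcal S(Q_2,\tau)$ and $u_1+u_2=1$ in $Q_2$, then $u_1\ge\kappa$ in $Q_r$ or $u_2\ge\kappa$ in $Q_r$.

Theorem 1.1 and Theorem 1.2(i) follow from three lemmas.

**Lemma 2.1.** *Condition (O) implies the conclusion of Theorem 1.1, in the local and in the nonlocal case.*

**Lemma 2.2.** *Condition (O) holds in the nonlocal case.*

**Lemma 2.3.** *Condition (O) holds in the local case if $\Theta\le1$.*

For Theorem 1.2(ii) we first solve a relaxed problem.

**Definition 2.4.** A *coarse solution* consists of a bounded function $\bar u\in W^{1,1}_{loc}(\mathbb R^d)$, a vector field $\bar\sigma$ with $\operatorname{div}\bar\sigma=0$ in $\mathcal D'(\mathbb R^d)$, and a weight $E\in L^1_{loc}(\mathbb R^d)$. We require that $\nabla\bar u,\bar\sigma,E$ are continuous on an open set $U$ of full measure, that $E>0$ on $U$, and that for some $K\ge1$
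$$|\partial_i\bar u|\le KE^{1/p_i},\qquad|\bar\sigma_i|\le KE^{1-1/p_i},\qquad\bar\sigma\cdot\nabla\bar u\ge E/K\quad\text{on }U. \tag{2.1}$$

**Proposition 2.5.** *Assume $p_1<p_j$ for all $j\ge2$ and $\sum_i1/p_i>1$. Then there is a coarse solution with $|\bar u|\le1$ and $\operatorname{osc}_{Q_r}\bar u=2$ for all $r>0$.*

**Proposition 2.6.** *For every coarse solution there are $\Lambda$, coefficients $a_i$, and a weak solution $u$ of (1.2) in $\mathbb R^d$ with $0\le u-\bar u\le\frac14$.*

To deduce Theorem 1.2(ii), keep one coordinate with exponent $p$ and all coordinates with larger exponents. Since $\Theta>1$, there are at least two such coordinates, and the two propositions apply to them. Extend the resulting solution as a constant in the remaining coordinates, with $a_i=1$ for those.

### 2.2. Auxiliary results

Given $k,\rho>0$, set
$$\ell_i=(k^{p_i}\rho)^{1/\alpha_i},\qquad B(x_0;k,\rho)=x_0+\prod_i(-\ell_i,\ell_i).$$
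The *rescaling of $u$ with parameters $(k,\rho)$* is
$$v(x)=k^{-1}u\big(x_0+(\ell_1x_1,\dots,\ell_dx_d)\big). \tag{2.2}$$
Under this change every summand of the operator acquires the same factor $k^{p_i-1}\ell_i^{-\alpha_i}=(k\rho)^{-1}$. Hence solutions become solutions with the same $\Lambda$, and the parameter $\tau$ of the class $\mathcal S$ becomes $k\rho\tau$.

**Lemma 2.7.** *Let $u\in\mathcal S(\Omega,\tau)$, $k>0$ and $w=(k-u)_+$. Let $0\le\zeta\le1$ be Lipschitz with compact support in $\Omega$, and put*
$$H=\big|\{u<k\}\cap\operatorname{supp}\zeta\big|\,\Big(k\tau+\sum_ik^{p_i}\|\partial_i\zeta\|_\infty^{\alpha_i}\Big).$$
*In the local case, $\sum_i\int_{\{\zeta=1\}}|\partial_iw|^{p_i}\le CH$. In the nonlocal case,*
$$\sum_i\iint_{\zeta(x)=\zeta(x')=1}|w(x)-w(x')|^{p_i}d\mu_i+\sum_i\iint_{\zeta(x)=1}w(x)\,(u(x')-k)_+^{p_i-1}d\mu_i\le CH. \tag{2.3}$$

*Proof.* Test with $w\zeta^P$. Since $0\le w\le k$, we get $-\mathcal E(u,w\zeta^P)\le H$. In the local case the claim follows from Young's inequality, because $(P-1)p_i/(p_i-1)\ge P$.

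In the nonlocal case, let a prime denote evaluation at $x'$. Up to the factor $a_i$, the integrand of $-\mathcal E(u,w\zeta^P)$ is
$$T=J_i(u'-u)(w\zeta^P-w'\zeta'^P).$$
It is symmetric in $x,x'$, so we may assume $u\le u'$. If $u\ge k$, then $T=0$. If $u<k\le u'$, then
$$T=(u'-u)^{p_i-1}w\zeta^P\ge\tfrac12w^{p_i}\zeta^P+\tfrac12w\zeta^P(u'-k)^{p_i-1}.$$
If $u'<k$, put $m=\max(\zeta,\zeta')$. Then
$$w\zeta^P-w'\zeta'^P\ge(w-w')m^P-Pk\,m^{P-1}|\zeta-\zeta'|,$$
and Young's inequality gives
$$T\ge\tfrac12(w-w')^{p_i}m^P-Ck^{p_i}|\zeta-\zeta'|^{p_i}.$$
The negative term occurs only if $x$ or $x'$ lies in $\{u<k\}\cap\operatorname{supp}\zeta$. Since $\alpha_i<p_i$,
$$\int\min(1,\|\partial_i\zeta\|_\infty|h|)^{p_i}|h|^{-1-\alpha_i}dh\le C\|\partial_i\zeta\|_\infty^{\alpha_i}.$$
So the integral of the negative term is at most $CH$. ∎

**Lemma 2.8.** *There is $\nu\in(0,1)$ with the following property. Let $B=B(x_0;k,\rho)$ and $u\in\mathcal S(B,\tau)$ with $k\rho\tau\le1$. If $|\{u<k\}\cap B|\le\nu|B|$, then $u\ge k/2$ in the concentric box of half the size.*

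*Proof.* By (2.2) we may assume $B=Q_1$, $k=1$ and $\tau=1$. Put
$$k_n=\tfrac12+2^{-n-1},\qquad g=k_n-k_{n+1},\qquad A_n=\{u<k_n\}\cap Q_{k_n},\qquad w=(k_n-u)_+ .$$
Let $Q'=Q_{k_{n+1}+g/2}$ and apply Lemma 2.7 with a cutoff equal to $1$ on $Q'$ and supported in $Q_{k_n}$. In both cases we obtain, for $0<r\le g/2$,
$$\frac1r\int_0^r\int_{x,\,x+te_i\in Q'}|w(x+te_i)-w(x)|^{p_i}dx\,dt\le Cr^{\alpha_i}g^{-P}|A_n| .$$
For each $t$, the integrand is supported in a set of measure at most $2|A_n|$. Let $s_*=\min s_i$. Changing one coordinate at a time and using Hölder's inequality, we get
$$\int_{Q_{k_{n+1}}}r^{-d}\int_{(0,r)^d}|w(x+h)-w(x)|\,dh\,dx\le Cr^{s_*}g^{-P}|A_n| . \tag{2.4}$$

Assume $|A_n|>0$ and define $r$ by $r^{-d}|A_n|=g/2$. Suppose first that $r\le g/2$. For $x\in A_{n+1}$ we have $w(x)\ge g$, while the mean of $w$ over $x+(0,r)^d$ is at most $g/2$. So the left side of (2.4) is at least $\frac g2|A_{n+1}|$, and
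$$|A_{n+1}|\le C^{n+1}|A_n|^{1+s_*/d}.$$
If $r>g/2$, then $|A_n|>(g/2)^{d+1}$, and the same inequality follows from $A_{n+1}\subset A_n$. The recursion gives $|A_n|\to0$ when $|A_0|$ is small enough. ∎

## 3. Proof of Lemma 2.1, Lemma 2.2 and Lemma 2.3

### 3.1. Proof of Lemma 2.1

Let $u$ be a bounded weak solution in $Q_1$ and let $x_0\in Q_{1/2}$. Let $I_0$ be an interval of length $\omega>0$ containing the values of $u$, and choose $\rho$ with $B(0;\omega,\rho)\subset Q_{1/2}$. Put
$$\lambda=1-\kappa,\qquad B_n=B(x_0;\lambda^n\omega,\beta^n\rho),$$
where $\beta\le2^{-P-1}$ will depend only on the data. We construct intervals $I_0\supset I_1\supset\cdots$ with $|I_n|=\lambda^n\omega$ and $u\in I_n$ in $B_n$. This proves (1.1), because the sides of $B_n$ decrease geometrically.

Suppose $I_0,\dots,I_n$ are given, and let $\varepsilon\le4^{-P}$. Subtract the left endpoint of $I_n$ from $u$ and rescale with parameters $(\lambda^n\omega,\varepsilon\beta^n\rho)$. Call the result $v$. The box $B_n$ becomes the box with half sides $\varepsilon^{-1/\alpha_i}\ge4$, and there $v$ is a solution with $0\le v\le1$. In the local case this gives $v,\,1-v\in\mathcal S(Q_2,0)$.

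In the nonlocal case we must control $v$ outside this box. For $j\le n$, the box $B_{n-j}$ becomes a box with half sides at least $(\varepsilon\beta^j)^{-1/\alpha_i}$, in which $|v|\le2^j$. Also $|v|\le2^n$ everywhere. Thus, for $x\in Q_2$ and all $j\ge0$,
$$|v(x+he_i)|\le2^j\quad\text{if }|h|\le h_{ij}:=\tfrac12(\varepsilon\beta^j)^{-1/\alpha_i}.$$
Replacing $v$ by $v_+$ changes $J_i(v(x)-v(x'))$ only if $|h|>h_{i0}$, and then by at most $(1+|v(x')|)^{P-1}$. Therefore $v_+\in\mathcal S(Q_2,\tau')$ with
$$\tau'\le C\sum_{j\ge0}2^{jP}\varepsilon\beta^j\le C\varepsilon .$$
The same holds for $(1-v)_+$. Fix $\varepsilon$ so that $C\varepsilon\le\tau$.

In both cases, (O) now shows that the values of $v$ in $Q_r$ lie in $[\kappa,1]$ or in $[0,1-\kappa]$. Fix $\beta$ so that $(\beta/\varepsilon)^{1/\alpha_i}\le r$ for all $i$. Then the image of $B_{n+1}$ lies in $Q_r$, which provides $I_{n+1}$. ∎

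### 3.2. Proof of Lemma 2.2

One of $u_1,u_2$, which we call $u$, satisfies $|\{u\ge\frac12\}\cap Q_1|\ge\frac12|Q_1|$. We will impose finitely many smallness conditions on $\tau\in(0,1]$, none of which depends on $u$.

*Step 1: positivity on some cube.* Let $0<4k\le k'\le1$ and $\tau\le k^{p-1}$. The second term in (2.3), at level $2k$, gives for each $i$
$$\big|\{(x,h):x,x'\in Q_1,\ u(x)<k,\ u(x')\ge k'\}\big|\le Ck^{p-1}(k')^{1-P}. \tag{3.1}$$

Let $X^0$ and $X^d$ be independent and uniformly distributed in $Q_1$. Let $X^i$ take its first $i$ coordinates from $X^d$ and the others from $X^0$. Consider levels $k_0=\frac12$ and $k_i\le k_{i-1}/4$, and assume $\tau\le k_d^{p-1}$. If $u(X^0)\ge k_0$ and $u(X^d)<k_d$, then for some $i$ we have $u(X^{i-1})\ge k_{i-1}$ and $u(X^i)<k_i$. By (3.1),
$$\frac12\cdot\frac{|\{u<k_d\}\cap Q_1|}{|Q_1|}\le C\sum_{i=1}^dk_i^{p-1}k_{i-1}^{1-P}.$$
Choose $k_1,\dots,k_d$ successively so that the right side is at most $2^{-d-1}\nu$.

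The half sides of $B(0;k_d,1)$ are at most $1$. Hence disjoint translates of this box inside $Q_1$ cover at least a fraction $2^{-d}$ of $Q_1$. Lemma 2.8 applies to at least one of them. We obtain constants $\kappa_0,\ell_0\in(0,1)$ and a point $x_*\in Q_1$ such that $u\ge\kappa_0$ in $Q_{\ell_0}(x_*)$.

*Step 2: moving the cube.* Suppose that $u\ge\kappa$ in $Q_\ell(x)$, where $\kappa,\ell\in(0,1)$ and $x\in Q_1$. Let $\tilde x\in Q_1$ differ from $x$ only in the $i$-th coordinate. We claim that $u\ge\kappa'$ in $Q_{\ell/4}(\tilde x)$ if $\tau\le\tau'$, where $\kappa',\tau'>0$ depend only on $\kappa,\ell$ and the data. In this step constants may depend on $\kappa$ and $\ell$.

Fix an integer $N$ with $N(p-1)>\sum_j1/s_j$. Let $k\le\kappa/2$ and $\tau\le k^{p-1}$. For $0\le n\le N$ put
$$t_n=2^{-n}k,\qquad Q^n=Q_{\ell(1-n/(2N))}(\tilde x).$$
The line in direction $e_i$ through any point of $Q^0$ meets $Q_\ell(x)$ in a segment of length $2\ell$. Hence, for almost every $\xi\in Q^0$,
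$$\int(u(\xi+he_i)-t_n)_+^{p_i-1}|h|^{-1-\alpha_i}dh\ge c>0 .$$
Apply (2.3) at level $t_n$, with a cutoff between $Q^{n+1}$ and $Q^n$. This gives
$$|\{u<t_{n+1}\}\cap Q^{n+1}|\le Ck^{p-1}\,|\{u<t_n\}\cap Q^n| .$$
After $N$ steps,
$$|\{u<t_N\}\cap Q_{\ell/2}(\tilde x)|\le Ck^{N(p-1)} .$$

The boxes $B(\xi;t_N,1)$ have volume $ck^{\sum_j1/s_j}$. If $k$ is small and $\xi\in Q_{\ell/4}(\tilde x)$, they lie in $Q_{\ell/2}(\tilde x)$. By the choice of $N$, Lemma 2.8 applies to *all* of them once $k$ is small enough. This proves the claim with $\kappa'=t_N/2$.

Finally, apply Step 2 $d$ times, replacing the coordinates of $x_*$ by $0$ one after another. This proves (O). ∎

### 3.3. Proof of Lemma 2.3

If all exponents are equal, (O) is the classical growth lemma for equations with $p$-growth [LaUr68]. Otherwise write $x=(y,z)$, where $y$ collects the coordinates with exponent $p$, and $z$ collects the others, with exponents $q_j>p$. Let $Q_1=Y\times Z$ and $\theta=\sum_j1/q_j$. The assumption $\Theta\le1$ reads
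$$p(1-\theta)\ge1 . \tag{3.2}$$

For $v$ of finite energy in $Q_1$, set
$$v_*(y)=\inf_Zv(y,\cdot),\qquad e_v(y)=\sum_j\int_Z|\partial_{z_j}v(y,z)|^{q_j}dz .$$
An *$r$-box* is a box in $Z$ with side lengths $r^{1/q_j}$, where $0<r\le1$. Its volume is $r^\theta$. Since $\theta<1$, Lemma 5.1 gives, for almost every $y$ and every $r$-box $B$,
$$\operatorname{osc}_Bv(y,\cdot)\le C\sum_j\big(r^{1-\theta}e_v(y)\big)^{1/q_j}. \tag{3.3}$$
For each $r$ fix a finite cover of $Z$ by $r$-boxes. Let $v_r(y)$ be the smallest of the means of $v(y,\cdot)$ over these boxes. Then
$$0\le v_r(y)-v_*(y)\le C\sum_j\big(r^{1-\theta}e_v(y)\big)^{1/q_j}. \tag{3.4}$$

The next lemma says that $v_*$ cannot jump.

**Lemma 3.1.** *Given $K,\delta>0$, there is $\varepsilon\in(0,1)$ with the following property. Let $0\le v\le1$ have energy at most $K$ in $Q_1$. If $|\{v_*=1\}|\ge\delta$ and $|\{\varepsilon\le v_*<1\}|\le\varepsilon$, then $|\{v_*<1\}|\le\delta$.*

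*Proof.* Suppose there are counterexamples $v^n$ with $\varepsilon_n\to0$. Along a subsequence, $v^n\to v$ in $L^1(Q_1)$, and $v$ has energy at most $K$. For fixed $r$ we have $v^n_r\to v_r$ in $L^1(Y)$. The right side of (3.4) tends to zero in $L^1(Y)$ as $r\to0$, uniformly over functions of energy at most $K$. Hence $v^n_*\to v_*$ in $L^1(Y)$. It follows that $v_*$ takes only the values $0$ and $1$, each on a set of measure at least $\delta$.

By Fubini's theorem there is a segment in $Y$, parallel to a coordinate axis, with two properties. The function $v_*$ takes only the values $0,1$ on it, each on a set of positive length. The restriction of $v$ to the product of the segment with $Z$ is a Sobolev function of finite energy. We parametrize the segment by $t$.

For every small $h$, Lebesgue's density theorem and continuity provide an interval $I$ of length $h$ such that $v_*=1$ on exactly half of $I$. Let $E_I$ be the energy of the restriction in $I\times Z$. By absolute continuity of the integral, $E_I\to0$ as $h\to0$. By Chebyshev's inequality we can choose $t_0,t_1\in I$, outside any given null set, with
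$$v_*(t_0)=0,\qquad v_*(t_1)=1,\qquad e_v(t_0),\,e_v(t_1)\le3E_I/h .$$

Take $r=h^p$. By (3.2), for $l=0,1$,
$$r^{1-\theta}e_v(t_l)\le3h^{p(1-\theta)-1}E_I\le3E_I .$$
The means of $v(t_0,\cdot)$ and $v(t_1,\cdot)$ over an $r$-box $B$ differ by at most
$$r^{-\theta}\int_{I\times B}|\partial_tv|\le\big(h^{p-1}r^{-\theta}E_I\big)^{1/p}\le E_I^{1/p},$$
again by (3.2). Together with (3.4), this yields
$$1=v_*(t_1)-v_*(t_0)\le E_I^{1/p}+C\sum_jE_I^{1/q_j}.$$
This is false for small $h$. ∎

We now prove (O) with $\tau=0$. By Lemma 2.7 there is a constant $K$ such that $\min(u,1)$ has energy at most $K$ in $Q_1$ for every $u\in\mathcal S(Q_2,0)$.

In particular, $e_{u_1}(y)\le2K/|Y|$ on at least half of $Y$. By (3.3) there is a fixed box $B_0\subset Z$, centred at $0$, such that $\operatorname{osc}_{B_0}u_1(y,\cdot)\le\frac12$ for these $y$. For each such $y$, one of $u_1(y,\cdot)$, $u_2(y,\cdot)$ is at least $\frac14$ on $B_0$. Thus one of $u_1,u_2$, which we call $u$, satisfies
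$$u\ge\tfrac14\text{ on }G\times B_0\quad\text{for some }G\subset Y\text{ with }|G|\ge|Y|/4 .$$

For $k\in(0,1]$, the rescaling of $u$ with parameters $(k,k^{-p})$ is
$$u^k(y,z)=k^{-1}u\big(y,(k^{1-p/q_j}z_j)_j\big).$$
It belongs to $\mathcal S(Q_2,0)$. Put $f_k=(\min(u^k,1))_*$. The rescaling fixes $y$, and the range of $z$ shrinks to $0$ as $k$ decreases. This has two consequences.

- There is a constant $k_0$ such that $f_k=1$ on $G$ for all $k\le k_0$.
- If $f_k(y)\ge\varepsilon$, then $f_{k'}(y)=1$ for all $k'\le\varepsilon k$.

Take $\varepsilon$ from Lemma 3.1 with $\delta=\min(\nu,\frac14)|Y|$, and let $k_n=\varepsilon^nk_0$. By the second property, the sets $\{\varepsilon\le f_{k_n}<1\}$ are pairwise disjoint. So one of them, with $n\le|Y|/\varepsilon$, has measure at most $\varepsilon$.

For this $n$, Lemma 3.1 gives $|\{f_{k_n}<1\}|\le\nu|Y|$, and therefore $|\{u^{k_n}<1\}\cap Q_1|\le\nu|Q_1|$. By Lemma 2.8, $u^{k_n}\ge\frac12$ in $Q_{1/2}$. Since $n$ is bounded in terms of the data, (O) follows. ∎

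**Remark 3.2.** The proof of Theorem 1.2(i) uses only scaling and Lemma 2.7. It therefore applies to every equation $\operatorname{div}A(x,u,\nabla u)=0$ with
$$A\cdot\xi\ge\Lambda^{-1}\sum_j|\xi_j|^{p_j},\qquad|A_i|\le\Lambda\Big(\sum_j|\xi_j|^{p_j}\Big)^{1-1/p_i}.$$
Letting $\rho\to\infty$ in Section 3.1 shows that bounded entire solutions are constant whenever (O) holds. So Liouville's theorem for (1.2) also holds for all coefficients exactly when $\Theta\le1$.

## 4. Proof of Proposition 2.5, Proposition 2.6 and Corollary 1.3

### 4.1. Proof of Proposition 2.5

Here $p=p_1$ and $\Theta=\sum_i1/p_i>1$. Write $z=(x_2,\dots,x_d)$ and $U=\{z\ne0\}$. The index $j$ runs from $2$ to $d$.

*The function.* For $|t|<1$ and $z\ne0$, put
$$k=1-t^2,\qquad R(t,z)=\Big(\sum_j|x_j|^{p_j}k^{p-p_j}\Big)^{1/p}.$$
The function $R$ is $C^1$, and $\partial_tR=2tmR/(pk)$, where $m$ is a convex combination of the positive numbers $p_j-p$. Since $k+t^2=1$,
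$$\partial_t(tR)=\frac Rk\Big(k+\frac{2m}pt^2\Big)\asymp\frac Rk . \tag{4.1}$$
Moreover $tR\to\pm\infty$ as $t\to\pm1$. Hence the equation
$$x_1=\bar u\,R(\bar u,z)$$
defines a $C^1$ function $\bar u$ from $U$ onto $(-1,1)$. From now on $k$ and $R$ are evaluated at $t=\bar u(x)$. We set $E=(k/R)^p$.

*Estimates.* We have $|x_1|\le R$ and $|x_j|^{p_j}k^{p-p_j}\le R^p$. These inequalities say that
$$|x_i|\le kE^{-1/p_i}\qquad(1\le i\le d). \tag{4.2}$$
In particular $E\le\min_i|x_i|^{-p_i}$. So $E$ is locally bounded away from the origin, and $|\{E>\lambda\}|\le2^d\lambda^{-\Theta}$. Since $\Theta>1$, we get $E\in L^1_{loc}(\mathbb R^d)$.

By (4.2), the derivative of $R$ with respect to $x_j$ at fixed $t$ is bounded by
$$CR^{1-p}|x_j|^{p_j-1}k^{p-p_j}\le CRE^{1/p_j}/k .$$
Together with (4.1) and $|\partial_tR|\le CR/k$, this gives
$$\partial_1\bar u\asymp E^{1/p},\qquad|\partial_i\bar u|\le CE^{1/p_i},\qquad|\partial_i\log E|\le CE^{1/p_i}/k . \tag{4.3}$$

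Under the dilations $x\mapsto(\lambda^{1/p_i}x_i)_i$, the function $\bar u$ is invariant and $E$ is divided by $\lambda$. Hence $\operatorname{osc}_{Q_r}\bar u=2$ for all $r$. With $T(x)=(x_i/p_i)_i$ we also get
$$T\cdot\nabla\bar u=0,\qquad T\cdot\nabla E=-E . \tag{4.4}$$

*The flux.* Put $W=E^{1-1/p}$ and $\psi_j=Wx_j/p_j$, and define
$$\bar\sigma_1=\sum_j\partial_j\psi_j,\qquad\bar\sigma_j=-\partial_1\psi_j .$$
By (4.2) and (4.3),
$$|\partial_j\psi_j|\le CE^{1-1/p},\qquad|\partial_1\psi_j|\le CE^{1-1/p_j}. \tag{4.5}$$
By (4.4), $T\cdot\nabla W=-(1-1/p)W$. Substituting this into the definition of $\bar\sigma_1$ gives
$$\bar\sigma=(\Theta-1)We_1-(\partial_1W)\,T .$$
The second term is orthogonal to $\nabla\bar u$. Therefore
$$\bar\sigma\cdot\nabla\bar u=(\Theta-1)W\partial_1\bar u\asymp E .$$
This proves (2.1).

It remains to cross the axis $\{z=0\}$. Suppose $z\to0$ while $x_1$ stays away from $0$. Then $R\ge|x_1|$ forces $k\to0$, so $\bar u\to\operatorname{sign}x_1$. Also $\psi_j\to0$. Thus $\bar u$ and $\psi_j$ extend continuously to $\mathbb R^d\setminus\{0\}$.

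The derivatives of $\bar u$ in (4.3), and those of $\psi_j$ in (4.5), are locally bounded away from the origin and locally integrable on $\mathbb R^d$. So the functions are absolutely continuous on almost every line in the relevant directions, and these derivatives are weak derivatives on $\mathbb R^d$. Consequently $\bar u\in W^{1,1}_{loc}(\mathbb R^d)$, and
$$\operatorname{div}\bar\sigma=\sum_j(\partial_1\partial_j\psi_j-\partial_j\partial_1\psi_j)=0\quad\text{in }\mathcal D'(\mathbb R^d).\qquad∎$$

### 4.2. Proof of Proposition 2.6

Consider the compact set
$$\mathcal K=\{(\xi,\sigma)\in\mathbb R^{2d}:\ |\xi_i|,|\sigma_i|\le K,\ \xi\cdot\sigma\ge1/K\}.$$
By Lemma 5.2, each $(\xi,\sigma)\in\mathcal K$ admits a skew-symmetric matrix $M$ and a finite set $V\subset\mathbb R^d$, with $0$ in the interior of its convex hull, such that
$$(\xi+g)_i(\sigma+Mg)_i>0\quad\text{for all }g\in V\text{ and all }i .$$
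This condition is open in $(\xi,\sigma)$. By compactness there are $\varepsilon,c>0$ and a finite list of pairs $(M,V)$ with the following property. For each point of $\mathcal K$, some pair in the list satisfies
$$(\xi'+g)_i(\sigma'+Mg)_i>0,\qquad c\le|(\xi'+g)_i|,\ |(\sigma'+Mg)_i|\le c^{-1} \tag{4.6}$$
for all $g\in V$, all $i$, and all $(\xi',\sigma')$ within distance $\varepsilon$ of that point.

For a cube $Q\subset U$ with centre $x_Q$, put
$$E_Q=E(x_Q),\qquad D_Q=\operatorname{diag}(E_Q^{1/p_i}),\qquad N_Q(x)=\big(D_Q^{-1}\nabla\bar u(x),\ E_Q^{-1}D_Q\bar\sigma(x)\big).$$
By (2.1), $N_Q(x_Q)\in\mathcal K$. By continuity, $U$ is up to a null set a countable disjoint union of open dyadic cubes $Q$ on which
$$|N_Q-N_Q(x_Q)|\le\varepsilon,\qquad\tfrac12\le E/E_Q\le2 .$$
Let $(M_Q,V_Q)$ be the pair assigned to $N_Q(x_Q)$.

Fix such a cube and consider the pyramid
$$w_0(x)=\Big(\min_{g\in V_Q}\big(1+(D_Qg)\cdot x\big)\Big)_+ .$$
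Since $0$ is interior to the convex hull of $D_QV_Q$, we have $w_0\le1$, and $\Pi=\{w_0>0\}$ is a bounded open polytope. By Vitali's covering theorem, $Q$ is filled up to a null set by disjoint sets $b_l+r_l\Pi$ with $r_l\le\frac14$. Define
$$w_Q(x)=\sum_lr_l\,w_0\big((x-b_l)/r_l\big).$$
This function is Lipschitz and vanishes outside $Q$. It satisfies $0\le w_Q\le\frac14$, and $\nabla w_Q\in D_QV_Q$ almost everywhere in $Q$.

Now set
$$u=\bar u+\sum_Qw_Q,\qquad\sigma=\bar\sigma+\sum_QE_Q\,D_Q^{-1}M_QD_Q^{-1}\nabla w_Q .$$
The terms have disjoint supports. The gradients in the first sum and the terms in the second are dominated by $C(1+E)$. Hence the series converge in $W^{1,1}_{loc}$ and in $L^1_{loc}$, respectively.

Each matrix $D_Q^{-1}M_QD_Q^{-1}$ is constant and skew-symmetric. So every term of the second series is divergence free, and $\operatorname{div}\sigma=0$ in $\mathcal D'(\mathbb R^d)$.

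At almost every $x\in Q$ we have, for some $g\in V_Q$,
$$\big(D_Q^{-1}\nabla u,\ E_Q^{-1}D_Q\sigma\big)=N_Q(x)+(g,M_Qg).$$
By (4.6), almost everywhere and for every $i$,
$$\sigma_i\,\partial_iu>0,\qquad|\partial_iu|\asymp E^{1/p_i},\qquad|\sigma_i|\asymp E^{1-1/p_i}.$$
Thus $a_i:=\sigma_i/J_i(\partial_iu)$ lies between two positive constants. Since $E\in L^1_{loc}$, the function $u$ has locally finite energy and $\sigma_i\in L_{loc}^{p_i/(p_i-1)}$. By mollification, $\operatorname{div}\sigma=0$ gives $\mathcal E(u,\varphi)=0$ for all test functions. ∎

This completes the proof of Theorem 1.2.

### 4.3. Proof of Corollary 1.3

We approximate the local energy as in [BBM01]. Let $u$ and $a_i$ be as constructed for Theorem 1.2(ii), so that $|u|\le2$. Write
$$\Delta_{i,h}v(x)=\frac{v(x+he_i)-v(x)}h,\qquad\pi_i^s(dh)=\tfrac12(1-s)p_i|h|^{(1-s)p_i-1}dh .$$
On $(-1,1)$, the measure $\pi_i^s$ is a probability measure that concentrates at $0$ as $s\to1$. Define
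$$F_s(v)=\sum_i\frac1{p_i}\int_{Q_2}\int_{\mathbb R}a_i(x)|\Delta_{i,h}v(x)|^{p_i}\pi^s_i(dh)\,dx,\qquad F(v)=\sum_i\frac1{p_i}\int_{Q_2}a_i|\partial_iv|^{p_i}.$$
We have $\Delta_{i,h}u\to\partial_iu$ in $L^{p_i}(Q_2)$ as $h\to0$, with bounded norms for $|h|<1$. The range $|h|\ge1$ contributes $O(1-s)$. Hence $F_s(u)\to F(u)$.

Let $u_s$ minimize $F_s$ among bounded functions equal to $u$ outside $Q_1$. By truncation and convexity, a minimizer with $|u_s|\le2$ exists. It is a weak solution in $Q_1$ with coefficients
$$\tfrac{p_i}2\big((a_i\mathbb 1_{Q_2})(x)+(a_i\mathbb 1_{Q_2})(x')\big).$$
Only pairs that meet $Q_1$ enter the equation. On those pairs the coefficients lie between positive constants independent of $s$.

Let $v$ be a weak-$*$ limit of $u_s$ along a sequence $s\to1$, and put $g_i^s=\int_{|h|<1}\Delta_{i,h}u_s\,\pi_i^s(dh)$. By Jensen's inequality,
$$\sum_i\frac1{p_i}\int_{Q_2}a_i|g_i^s|^{p_i}\le F_s(u_s)\le F_s(u).$$
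Also $g_i^s\to\partial_iv$ in the sense of distributions. Therefore $F(v)\le F(u)$. Since $v=u$ outside $Q_1$ and $u$ solves (1.2), strict convexity gives $v=u$.

Thus $u_s\to u$ weakly-$*$. The oscillation is lower semicontinuous under this convergence, and $\operatorname{osc}_{Q_r}u>1$ for every $r$. ∎

## 5. Appendix

The first lemma is the standard anisotropic Morrey inequality.

**Lemma 5.1.** *Let $\theta=\sum_j1/q_j<1$, and let $B$ be a box with side lengths $r^{1/q_j}$. If $f\in W^{1,1}(B)$ and $e=\sum_j\int_B|\partial_jf|^{q_j}$, then*
$$\operatorname{osc}_Bf\le C\sum_j(r^{1-\theta}e)^{1/q_j}.$$

*Proof.* By approximation we may assume that $f$ is smooth. Given $z\in B$, choose nested boxes $B=B_0\supset B_1\supset\cdots$ containing $z$, with parameters $r_l=2^{-l}r$. By the inequalities of Poincaré and Hölder, the means of $f$ over $B_l$ and $B_{l+1}$ differ by at most
$$C\sum_jr_l^{1/q_j}\,|B_l|^{-1}\int_{B_l}|\partial_jf|\le C\sum_j(r_l^{1-\theta}e)^{1/q_j}.$$
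Summing over $l$ bounds the distance from $f(z)$ to the mean over $B$. ∎

The second lemma is the algebraic fact behind the lamination.

**Lemma 5.2.** *Let $\xi,\sigma\in\mathbb R^d$ with $\xi\cdot\sigma>0$. There are a skew-symmetric matrix $M$ and a finite set $V$, with $0$ in the interior of its convex hull, such that $(\xi+g)_i(\sigma+Mg)_i>0$ for all $g\in V$ and all $i$.*

*Proof.* Put $b_i=\xi_i\sigma_i$. If all $b_i$ are positive, take $M=0$ and $V=\{\pm\delta e_i:1\le i\le d\}$ with $\delta$ small.

Otherwise some $b_i$ is non-positive, and the positive $b_i$ sum to at least $\xi\cdot\sigma$. So we can choose $c_i>0$ with $\sum_ic_i=\xi\cdot\sigma$ and with $c_i<b_i$ whenever $b_i>0$. Define vectors $\eta,\vartheta$ as follows.

- If $b_i\ne0$, let $\lambda_i=(1-c_i/b_i)^{1/2}>0$, $\eta_i=\lambda_i\xi_i$ and $\vartheta_i=-\lambda_i\sigma_i$.
- If $b_i=0$, choose $\eta_i,\vartheta_i$ with $\eta_i\vartheta_i=c_i$ and $|\xi_i\vartheta_i+\sigma_i\eta_i|<c_i$. For this, take $\eta_i$ small if $\xi_i=0$, and $\vartheta_i$ small otherwise.

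In both cases,
$$\eta_i\vartheta_i=c_i-b_i,\qquad(\xi_i\pm\eta_i)(\sigma_i\pm\vartheta_i)=c_i\pm(\xi_i\vartheta_i+\sigma_i\eta_i)>0 .$$
Thus $\eta\cdot\vartheta=0$ and $\eta\ne0$. The matrix $M=(\vartheta\eta^T-\eta\vartheta^T)/|\eta|^2$ is skew-symmetric and satisfies $M\eta=\vartheta$. The required inequalities therefore hold for $g=\pm\eta$. For small $\delta$ they persist on
$$V=\{\eta\pm\delta e_i,\ -\eta\pm\delta e_i:1\le i\le d\},$$
whose convex hull contains all the points $\pm\delta e_i$. ∎
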